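\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\D}{\Delta}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\w}{\omega}
\newcommand{\id}{{\bf 1}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[Superrigidity of boundary operator algebras]{Superrigidity of boundary operator algebras for affine building lattices}
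\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a uniform lattice on an irreducible affine building of dimension at least two, possibly exotic, with boundary $\Om$. The $C^*$-algebra $C(\Om)\rtimes\G$ is known not to determine $\G$. We show that, together with its subalgebra $C(\Om)$, it determines the group and the action up to finite amplification, among all topologically free actions of all countable groups. The amplifications which occur are governed exactly by the order of the class of the identity. The proof describes every continuous cocycle of the boundary action with values in a discrete group. For torsion free type rotating lattices of type $\widetilde A_n$, the $n$th power of the order of the identity class divides the Euler characteristic.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\D$ be a thick, locally finite, irreducible affine building of dimension $n\ge2$. Let $\G$ be a uniform lattice in $\aut(\D)$, that is, a subgroup which acts properly and cocompactly. These hypotheses are in force throughout. Exotic buildings of types $\widetilde A_2$, $\widetilde C_2$, $\widetilde G_2$ are allowed, and $\G$ may have torsion. The boundary $\Om$ is the Cantor set of chambers at infinity, and the boundary algebra is $\cA(\G)=C(\Om)\rtimes\G$. All crossed products are reduced.

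How much of $\G$ is recorded in $\cA(\G)$? For a free uniform tree lattice, G.~Robertson \cite{R2} showed that the algebra determines the group, and that the class of the identity in $K_0$ has order $-\chi(\G)$. In higher rank, K-theory distinguishes some lattices \cite{RS}, but nonisomorphic lattices can have the same algebra \cite{R3}. Our main result says that the missing information lies in the position of the subalgebra $C(\Om)$.

Call an action of a group $\La$ on a compact space $Y$ a \emph{$k$-fold amplification} of the action of $\G$ on $\Om$ if there are subgroups $F\lhd\La_0\le\La$, with $|F|\cdot[\La:\La_0]=k<\infty$, such that
\begin{itemize}
\item $Y=\La\times_{\La_0}Y_0$ is induced from a $\La_0$-space $Y_0$ on which $F$ acts freely;
\item the action of $\La_0/F$ on $Y_0/F$ is conjugate to that of $\G$ on $\Om$.
\end{itemize}
Conjugacy includes an isomorphism of the acting groups. Let $[\id]$ denote the class of the constant function $1$ in the group of coinvariants $C(\Om,\ZZ)_\G$.

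\begin{main}\label{main1}
Let a countable group $\La$ act topologically freely on a compact metrizable space $Y$. The following are equivalent.
\begin{itemize}
\item[(1)] Some isomorphism $\cA(\G)\to C(Y)\rtimes\La$ carries $C(\Om)$ onto $C(Y)$.
\item[(2)] The action of $\La$ on $Y$ is a $k$-fold amplification of the action of $\G$ on $\Om$, where $(k-1)[\id]=0$.
\end{itemize}
If these hold and $Y$ is minimal and strongly proximal, then $\La\cong\G$ and the two actions are conjugate.
\end{main}

Theorem \ref{main1} is proved in Section \ref{algebra}. Condition (1) says that the actions are continuously orbit equivalent \cite{Re}, \cite[Theorem 1.2]{Li}. Rigidity for this relation was studied by X.~Li \cite{Li}. Superrigidity theorems are known for shifts and generalized shifts \cite{CJ,J}. Theorem \ref{main1} has no measure theoretic counterpart, since the action on $\Om$ is amenable \cite{Le}, and so is measurably orbit equivalent to an action of $\ZZ$ \cite{CFW}. Quasi-isometric rigidity \cite{KL} already restricts the groups $\La$ which can satisfy (1), but it is not used here.

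As in A.~Furman's work on measure preserving actions \cite{F}, the theorem is deduced from a result on cocycles. A \emph{cocycle} is a map $c:\G\times\Om\to\La$ with $c(\g'\g,\w)=c(\g',\g\w)c(\g,\w)$. There are two evident kinds: homomorphisms on $\G$, and the Busemann cocycle. They combine into a single cocycle
\[
\beta:\G\times\Om\to\G^\sharp ,
\]
defined in Section \ref{buildings}. The group $\G^\sharp$ is an extension of $\G$ with kernel $\ZZ^n$, and equals $\G\times\ZZ^n$ if $\G$ is type preserving. Up to a finite group, $\beta$ is universal.

\begin{main}\label{main2}
Let $c:\G\times\Om\to\La$ be a continuous cocycle with values in any discrete group. Then there are a surjection of groups $\widetilde\G\to\G^\sharp$ with finite kernel, a continuous cocycle $\widetilde\beta:\G\times\Om\to\widetilde\G$ lifting $\beta$, a homomorphism $\rho:\widetilde\G\to\La$ and a continuous map $b:\Om\to\La$ such that
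\[
c(\g,\w)=b(\g\w)\,\rho(\widetilde\beta(\g,\w))\,b(\w)^{-1}.
\]
\end{main}

The proof occupies Sections \ref{holonomy} and \ref{cocycles}. The closest earlier results concern real valued cocycles over Weyl chamber flows of real Lie groups \cite{KS,DK}. Holonomy along stable sets, which is our starting point, was applied to discrete valued cocycles by K.~Schmidt \cite{Sch}. D.~Damjanovi\'c and A.~Katok \cite{DK} control such holonomy by means of the Steinberg presentation of the ambient group. An exotic building has no such group. Its place is taken by Proposition \ref{transport}, a geometric statement modelled on the centrality of $K_2$ in the Steinberg group \cite{St}.

Theorem \ref{main1} gives a dynamical meaning to the order of $[\id]$. The next result, proved in Section \ref{identity}, is a higher rank form of the relation between this order and the Euler characteristic.

\begin{main}\label{main3}
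Suppose that $\D$ has type $\widetilde A_n$ and that $\G$ is torsion free and type rotating. Then $[\id]$ has finite order $N$, and $N^n$ divides $\chi(\G)$.
\end{main}

The order of the identity class in $K_0(\cA(\G))$ divides $N$. It was known to be finite, and to divide $\chi(\G)$ when $n=2$ \cite{R1}. Theorem \ref{main3} settles part of a conjecture of Robertson and Steger, though not all of it (Remark \ref{RSconj}).

Recall that the topological full group $[[\G]]$ consists of the homeomorphisms of $\Om$ which agree locally with elements of $\G$. Theorem \ref{main1} yields the following form of Mostow rigidity. It applies, for instance, to torsion free lattices in $\PGL(n+1,\FF)$ acting on the variety of complete flags, where $\FF$ is a nonarchimedean local field.

\begin{maincorollary}\label{cor}
Let $\D',\G',\Om'$ satisfy the same hypotheses as $\D,\G,\Om$. The following are equivalent, and imply that $\G\cong\G'$.
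\begin{itemize}
\item[(1)] The pairs $(\cA(\G),C(\Om))$ and $(\cA(\G'),C(\Om'))$ are isomorphic.
\item[(2)] The abstract groups $[[\G]]$ and $[[\G']]$ are isomorphic.
\item[(3)] The two boundary actions are conjugate.
\end{itemize}
\end{maincorollary}

\section{Apartments and wall trees}\label{buildings}

This section fixes notation and lists standard facts, for which see \cite[Chapters 9, 10]{Ron}, \cite{W} and \cite[Section 2]{CL}. We use the complete system of apartments.

Identify the Coxeter complex of $\D$ with a euclidean vector space $\bA$ whose origin is a special vertex. The affine Weyl group is $L\rtimes W$, where $L\cong\ZZ^n$ consists of translations. A \emph{cone} is a closed Weyl chamber of $W$, and a \emph{mirror} is a reflecting hyperplane of $W$. Fix a cone $C_+$, bounded by mirrors $V_1,\dots,V_n$.

A \emph{flat} is a type preserving isomorphism $f$ from $\bA$ onto an apartment of $\D$. A face $Q$ of a cone determines a simplex $f[Q]$ at infinity, and we put $\w_f=f[C_+]$. The \emph{translates} of $f$ are the flats $f^a(x)=f(x+a)$, $a\in L$. Two flats \emph{agree towards} a subset of $\bA$ if they agree on some translate of that subset. Let $\Om^\eta$ be the set of chambers opposite $\eta\in\Om$.

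\begin{itemize}
\item[(B1)] The set on which two flats $f,g$ agree is convex. If it contains $p$, and $f[C]=g[C]$ for a cone $C$, then it contains $p+C$. Whenever $f[C]=g[C]$, some translate of $f$ agrees with $g$ towards $C$.
\item[(B2)] If $\w$ is opposite $f[C]$, there is a unique flat $g$ which agrees with $f$ towards $C$ and has $g[-C]=\w$. It agrees with $f$ on any prescribed bounded set once $\w$ is close enough to $f[-C]$.
\item[(B3)] Each $\Om^\eta$ is open and dense. Hence any finitely many chambers have a common opposite.
\end{itemize}

Let $V$ be a mirror. Write $\bA=\RR\times V$, scaling the first coordinate so that the walls parallel to $V$ are $\{j\}\times V$, $j\in\ZZ$. The vector $a_V=(2,0)$ lies in $L$, and $a_{V_1},\dots,a_{V_n}$ is a basis of $L$.

Associated with $V$ is the \emph{wall tree} $T$. Its vertices are alternately even and odd, and their degrees are finite, at least three, and depend only on parity. A \emph{line} is a simplicial embedding $\ell:\RR\to T$ with $\ell(0)$ even. Fix a line $\ell_0$. For each flat $f$, the parallel set of the wall $f(V)$ is the image of an isometric embedding $\Phi:T\times V\to\D$ such that
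\[
\Phi\ell:=\Phi\circ(\ell\times1_V)
\]
is a flat for every line $\ell$, and $\Phi\ell_0=f$. Call $\Phi$ a \emph{$V$-chart at $f$}. In the next two statements, $C$ is a cone with a panel $Q$ contained in $V$.

\begin{itemize}
\item[(B4)] The $V$-charts at $\Phi\ell$ are the maps $\Phi\circ(m\times1_V)$, where $m\in\aut(T)$ and $m\ell_0=\ell$. A flat which agrees with $\Phi\ell$ towards a half-space bounded by $V$ has the form $\Phi\ell'$. The chart $\Phi$ identifies the ends of $T$ with the chambers at infinity containing $f[Q]$.
\item[(B5)] Suppose that $g$ agrees with $\Phi\ell$ towards $C$. Then $g=\Psi\ell'$, where $\ell'$ agrees with $\ell$ on a half-line and $\Psi$ is a $V$-chart \emph{asymptotic to $\Phi$ along $Q$}. This means that $\Phi$ and $\Psi$ give the same identification of ends with chambers, and that for every finite subtree $T_0$ they agree on $T_0\times(v+Q)$ for some $v\in V$.
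\end{itemize}

Statement (B5) expresses the canonical isomorphism of both wall trees with the panel tree of $f[Q]$. By (B4), the following \emph{move} is always possible. Let $C'$ be the other cone containing $Q$, and let $\w\ne f[C]$ be a chamber containing $f[Q]$. Then there is a flat $g$ with $g[C']=\w$ which agrees with $f$ towards the half-space bounded by $V$ and containing $C$.

Finally we define $\beta$. Let $A$ be the group of automorphisms of the complex $\bA$ which send $C_+$ to a translate of $C_+$. Put
\[
\G^\sharp=\{(\g,a)\in\G\times A\ ;\ \g \text{ and } a \text{ induce the same permutation of types}\}.
\]
This group maps onto $\G$ with kernel $L$. Fix a vertex $O\in\D$ of the same type as the origin. Let $r_\w:\D\to\bA$ be the type preserving retraction centred at $\w$ which sends the sector $[O,\w)$ onto $C_+$. Its restriction to a bounded set is a locally constant function of $\w$. Define
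\[
\beta(\g,\w)=(\g,a),\qquad\text{where}\quad r_{\g\w}\circ\g=a\circ r_\w .
\]
This is a continuous cocycle. For a flat $f$, the map $r_{\w_f}\circ f$ is a translation $t(f)\in L$, and $t(f^a)=t(f)+a$.

\section{Holonomy}\label{holonomy}

Let $c$ be as in Theorem \ref{main2}. Replace $\La$ by $\La\times\G^\sharp$ and $c$ by $(c,\beta)$. There is now a homomorphism $\pi:\La\to\G^\sharp$ with $\pi\circ c=\beta$. It will be enough to find a subgroup $\widetilde\G\le\La$, which $\pi$ maps onto $\G^\sharp$ with finite kernel, and a continuous map $b:\Om\to\ker\pi$, such that
\begin{equation}\label{goal}
b(\g\w)^{-1}c(\g,\w)b(\w)\in\widetilde\G\qquad(\g\in\G,\ \w\in\Om).
\end{equation}
The left side is then $\widetilde\beta$, and $\rho$ is the projection to the original group.

\begin{lemma}\label{h}
There is a number $R>0$, and for any flats $f,g$ which agree on a ball of radius $R$ there is an element $h(g,f)\in\La$, with the following properties.
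\begin{itemize}
\item[(a)] $h(f'',f')h(f',f)=h(f'',f)$ if the three flats agree on a common ball of radius $R$.
\item[(b)] $h(\g ga^{-1},\g fa^{-1})=c(\g,\w_g)h(g,f)c(\g,\w_f)^{-1}$ for $(\g,a)\in\G^\sharp$. In particular $h(g^a,f^a)=h(g,f)$ for $a\in L$.
\item[(c)] $h(g,f)=1$ if $\w_g=\w_f$. Given $f$, the same is true if $g$ agrees with $f$ on a large enough ball about the origin.
\item[(d)] $\pi(h(g,f))=t(g)-t(f)\in L$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $D$ so that the $\G$-translates of the ball $B(O,D)$ cover $\D$. Let $S$ be the finite set of $\varepsilon\in\G$ with $d(O,\varepsilon O)\le2D+1$. The elements $c(\varepsilon,\w)$, $\varepsilon\in S$, and the restriction of $r_\w$ to $B(O,D+1)$, are locally constant in $\w$. By compactness there is $R\ge1$ such that they are the same for $\w$ and $\w'$ whenever, for some $x\in B(O,D)$, the sectors $[x,\w)$ and $[x,\w')$ coincide within distance $R$ of $x$.

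If $f,g$ agree on $B(p,R)$, choose $\delta\in\G$ with $\delta f(p)\in B(O,D)$, and put
\[
h(g,f)=c(\delta,\w_g)^{-1}c(\delta,\w_f).
\]
Let $p',\delta'$ be another choice, with $|p-p'|\le1$. Then $\delta'=\varepsilon\delta$ with $\varepsilon\in S$, and $c(\varepsilon,\delta\w_f)=c(\varepsilon,\delta\w_g)$. By the cocycle identity, both choices give the same value. The possible centres $p$ form a convex set, so $h$ is well defined.

Properties (a) and (c) follow from the formula, and (b) follows on using $\delta\g^{-1}$ in place of $\delta$. For (d), write $\beta(\delta,\w_f)=(\delta,a_f)$, and similarly for $g$. Then $r_{\delta\w_f}\circ\delta\circ f=a_f\circ t(f)$. Near $p$ the left side is unchanged when $f$ is replaced by $g$. Therefore $a_g^{-1}a_f$ is translation by $t(g)-t(f)$.
\end{proof}

A \emph{path} is a sequence of flats $f_0,\dots,f_j$ in which any two consecutive terms agree towards some cone. Its \emph{holonomy} is $h(f_j,f_{j-1})\cdots h(f_1,f_0)$. It is a \emph{$V$-path} if consecutive terms agree towards a half-space bounded by the mirror $V$. Let $H_V(f)$ be the set of holonomies of $V$-paths from $f$ to its translates. By Lemma \ref{h}(b), this is a subgroup of $\La$, and
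\begin{equation}\label{translate}
H_V(f^a)=H_V(f)\qquad(a\in L).
\end{equation}
By Lemma \ref{h}(d), $\pi$ sends the holonomy of a path from $f$ to $f^a$ to $a$.

We now present $H_V(f)$ as a quotient of the fundamental group of a graph. A \emph{segment} is a directed edge path in $T$ without backtracking. Let $\cG_k$ be the directed graph whose vertices are the segments of length $k$ and whose edges are the segments of length $k+1$, each running from its initial to its final subsegment. A \emph{walk} may traverse edges in either direction. Its \emph{degree} is the number of forward steps minus the number of backward steps. Walks are composed from right to left.

Fix $k$ so that $[0,k]\times V$ contains a ball of radius $R$. Put $\cG=\cG_k$ and $s(\ell)=\ell[0,k]$. Let $\Phi$ be a $V$-chart at $f$, and let $w$ be a walk from $s(\ell)$ to $s(\ell')$ with edges $e_1,\dots,e_j$. Choose a line $\ell_i$ containing the segment $e_i$, for each $i$. Reparametrize the terms after the first in the sequence
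\begin{equation}\label{chain}
\ell,\ \ell_1,\ \dots,\ \ell_j,\ \ell'
\end{equation}
by even translations, so that consecutive terms agree along the vertex of $w$ between them. Apply $\Phi$, and let $h_\Phi(\ell',w,\ell)$ be the product of the values of $h$ on consecutive terms. By Lemma \ref{h}(a), this depends neither on the choice of the $\ell_i$ nor on backtracking in $w$. We obtain a homomorphism
\[
\Phi_*:\pi_1(\cG,s(\ell_0))\to\La,\qquad \Phi_*(w)=h_\Phi(\ell_0,w,\ell_0).
\]

\begin{lemma}\label{graph}
The element $h_\Phi(\ell',w,\ell)$ is the holonomy of a $V$-path from $\Phi\ell$ to $(\Phi\ell')^a$, where $a=-\frac12\deg(w)a_V$. The image of $\Phi_*$ is $H_V(f)$. The graph $\cG$ is connected and has a closed walk of degree $2$, so that $\pi(H_V(f))=\ZZ a_V$.
\end{lemma}

\begin{proof}
Two lines which agree on an interval can be spliced there. This gives a third line which agrees with each of them on a half-line containing the interval. Inserting these lines turns (\ref{chain}) into a $V$-path without changing the product. Its last line is $x\mapsto\ell'(x-\deg w)$.

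Conversely, by (B4), a $V$-path starting at $f$ comes from a sequence of lines in which consecutive terms agree on half-lines. Sliding a segment of length $k$ along each line, from one overlap to the next, gives a walk with the same holonomy.

For the last assertion it is enough to join any two lines by such a sequence. By changing one end at a time, we can pass from the first line to a translate of the second. If $\ell$ has ends $(\xi,\xi')$ and $\xi''$ branches off at $\ell(i)$, then the sequence $(\xi,\xi')$, $(\xi,\xi'')$, $(\xi',\xi'')$, $(\xi',\xi)$ joins $\ell$ to its reflection in $i$. These reflections generate all even translations.
\end{proof}

The next result is the heart of the proof, and the place where higher rank is used.

\begin{proposition}\label{transport}
Let $x$ be the holonomy of a path from $f$ to $g$, and let $\Phi$ be a $V$-chart at $f$. Then there is a $V$-chart $\Psi$ at $g$ such that
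\[
\Psi_*(w)=x\,\Phi_*(w)\,x^{-1}\qquad\text{for all } w\in\pi_1(\cG,s(\ell_0)).
\]
In particular $H_V(g)=xH_V(f)x^{-1}$.
\end{proposition}

\begin{proof}
Call a pair $(f,g)$ of flats which agree towards a cone \emph{good} if the conclusion holds with $x=h(g,f)$, for every $V$-chart at $f$. We must show that all such pairs are good. By Lemma \ref{h}(a), if $f,f',g$ agree towards a common cone, and $(f,f')$, $(f',g)$ are good, then $(f,g)$ is good.

\smallskip
\noindent{\sc Case 1}. \emph{The flats agree towards $C\cup C'$, where $C,C'$ are the two cones containing a panel $Q\subset V$.}

Take $\Psi$ asymptotic to $\Phi$ along $Q$, with $g=\Psi\ell'$, as in (B5). The line $\ell'$ has the same ends as $\ell_0$ and agrees with it on a half-line, so $\Psi$ is a chart at $g$. If two lines $\ell,\hat\ell$ agree on an interval of length $k$, then their four images under $\Phi$ and $\Psi$ agree on a common ball of radius $R$. Hence
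\begin{equation}\label{square}
h(\Psi\hat\ell,\Psi\ell)=h(\Psi\hat\ell,\Phi\hat\ell)\,h(\Phi\hat\ell,\Phi\ell)\,h(\Psi\ell,\Phi\ell)^{-1}.
\end{equation}
Multiply these identities along the sequence (\ref{chain}) for a closed walk $w$. The result is $\Psi_*(w)=h(g^a,f^a)\Phi_*(w)h(g,f)^{-1}$ for some $a\in L$, and $h(g^a,f^a)=h(g,f)$.

\smallskip
\noindent{\sc Case 2}. \emph{The flats agree towards a half-space bounded by a mirror other than $V$.}

The interior of this half-space meets $V$, so it contains the relative interior of a panel $Q\subset V$. Both cones on $Q$ lie in the half-space, and Case 1 applies.

\smallskip
\noindent{\sc Case 3}. \emph{The flats agree towards a half-space $E$ bounded by $V$.}

Since $W$ is irreducible of rank at least two, $V$ contains a face $\tau$ of codimension two which lies in $2m$ cones, with $m\ge3$. Label the panels containing $\tau$ cyclically as $v_j$, $j\in\ZZ/2m\ZZ$, and let $C_j$ be the cone between $v_j$ and $v_{j+1}$. Choose the labels so that $v_2\subset V$ and $C_0,C_1\subset E$.

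The residue of $f[\tau]$ at infinity is a thick generalized $m$-gon. Regard it as a graph of diameter $m$ and girth $2m$, whose vertices are panels and whose edges are chambers. Put $x_j=f[v_j]$ and $y=g[v_3]$. Thus $y$ is a neighbour of $x_2$ other than $x_1$. We make three moves, each retaining the half-space which contains $C_0$.
\begin{itemize}
\item[(i)] Move across the mirror through $v_1$, to get $f_1$ with $f_1[v_2]\ne x_2$. Put $z=f_1[v_m]$. The path $x_2,x_1,f_1[v_2],\dots,f_1[v_m]$ has length $m$ and no backtracking, so $z$ is opposite $x_2$.
\item[(ii)] There is a geodesic $x_2,y,\dots,z',z$. It is distinct from the path in (i), so $z'\ne f_1[v_{m-1}]$. Move across the mirror through $v_m$, to get $f_2$ with $f_2[v_{m+1}]=z'$.
\item[(iii)] Move across the mirror through $v_1$, to get $f_3$ with $f_3[v_2]=x_2$. This mirror contains $v_{m+1}$, so $f_3[v_{m+1}]=z'$.
\end{itemize}
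The path $f_3[v_2],\dots,f_3[v_{m+1}]$ has length $m-1$, and is therefore the unique geodesic from $x_2$ to $z'$. It follows that $f_3[v_3]=y$.

All five flats $f,f_1,f_2,f_3,g$ agree towards $C_0$. The mirrors through $v_1$ and $v_m$ differ from $V$, because $m\ge3$, so the three moves are good by Case 2. Moreover $f_3[C_j]=g[C_j]$ for $j=1,2$. By (B1), $f_3$ and $g$ agree towards $C_1\cup C_2$, and $(f_3,g)$ is good by Case 1. Hence $(f,g)$ is good.

\smallskip
\noindent{\sc Case 4}. \emph{The flats agree towards an arbitrary cone $C_0$.}

Let $C_0,C_1,\dots,C_r=-C_0$ now be a minimal gallery of cones, and put $f_0=f$. Obtain $f_j$ from $f_{j-1}$ by a move across the mirror between $C_{j-1}$ and $C_j$, with $f_j[C_j]=g[C_j]$. The retained half-space contains $C_0,\dots,C_{j-1}$. Each move is good by Case 2 or 3, and $f_r=g$ by (B2).
\end{proof}

\section{Cocycle superrigidity}\label{cocycles}

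Let $H(f)$ be the group generated by $H_{V_1}(f),\dots,H_{V_n}(f)$. Each of its elements is the holonomy of a path from $f$ to a translate of $f$. By Proposition \ref{transport} and (\ref{translate}), each $H_{V_i}(f)$ is normal in $H(f)$. By Lemma \ref{graph}, $\pi(H(f))=L$. The first aim is to show that the kernel of this surjection is finite.

\begin{lemma}\label{fg}
Each group $H_V(f)$ is finitely generated.
\end{lemma}

\begin{proof}
The locally compact group $\aut(T)$ acts properly and cocompactly on the connected graph $\cG$, which is therefore quasi-isometric to $T$. Hence, for some $r$, the fundamental group of $\cG$ is generated by conjugates of closed walks of length at most $r$. Take $r$ so large that one such walk is based at $s(\ell_0)$ and has degree $-2$.

For a flat $g$ and a $V$-chart $\Psi$ at $g$, let $J(g)$ be generated by the finitely many elements $\Psi_*(w)$, where $w$ is a closed walk at $s(\ell_0)$ of length at most $r$. By (B4), $J(g)$ does not depend on $\Psi$. By Proposition \ref{transport}, the holonomy of any path from $g$ to $g'$ conjugates $J(g)$ onto $J(g')$. Now $J(g)$ itself contains the holonomy of a path from $g$ to $g^{a_V}$. Therefore $J(g^{a_V})=J(g)$.

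Let $\Phi$ be a $V$-chart at $f$. Consider a generator $u^{-1}wu$ of $\pi_1(\cG,s(\ell_0))$, where $w$ has length at most $r$. We may assume that $w$ is based at a segment with even initial vertex, say $s(\ell)$. Then $\Phi_*(u^{-1}wu)=x^{-1}yx$, where $y=h_\Phi(\ell,w,\ell)\in J(\Phi\ell)$, and $x=h_\Phi(\ell,u,\ell_0)$ is the holonomy of a path from $f$ to $(\Phi\ell)^a$ with $a\in\ZZ a_V$. Thus $x^{-1}yx\in J(f)$, and $H_V(f)=J(f)$.
\end{proof}

\begin{lemma}\label{tree}
Let $M$ be a group of parity preserving automorphisms of $T$ which is transitive on lines. Then every $M$-invariant class in $H^1(\cG_k,\RR)$ is a multiple of the degree.
\end{lemma}

This elementary lemma is proved in Section \ref{appendix}.

\begin{proposition}\label{finite}
The group $K=H(f)\cap\ker\pi$ is finite.
\end{proposition}

\begin{proof}
Write $H=H(f)$. Let $V$ be one of the $V_i$, and let $\Phi$ be a $V$-chart at $f$. Any $x\in K$ is the holonomy of a path from $f$ to itself. By Proposition \ref{transport} and (B4), $x\Phi_*(w)x^{-1}=\Phi_*(mw)$ for some $m\in\aut(T)$ fixing $\ell_0$. The walks $mw$ and $w$ have the same length and base point. So each element of $H_V(f)$ has only finitely many conjugates under $K$.

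By Lemma \ref{fg}, it follows that the intersection $Z$ of $K$ with the centre of $H$ has finite index in $K$. The group $H/Z$ is finite-by-$\ZZ^n$, hence finitely presented. As $H$ is finitely generated, so is the central subgroup $Z$, and hence so is $K$. By Schur's theorem $[K,K]$ is finite. The torsion elements of $K$ therefore form a finite normal subgroup $K_t$ of $H$, and $K/K_t$ is free abelian. Since $H$ centralizes a subgroup of finite index in $K/K_t$, it centralizes $K/K_t$.

Let $\overline H_V$ be the image of $H_V(f)$ in $H/K_t$. It is a central extension of $\ZZ a_V$ by a subgroup of $K/K_t$, so it is free abelian. We claim that $\pi$ is injective on $\overline H_V$.

Let $\psi:H_V(f)\to\RR$ be a homomorphism and let $\ell$ be a line. By Lemma \ref{graph} there is a walk $u$ of degree zero from $s(\ell_0)$ to $s(\ell)$, and $x=h_\Phi(\ell,u,\ell_0)$ is the holonomy of a path from $f$ to $\Phi\ell$. Proposition \ref{transport} and (B4) provide $m\in\aut(T)$, with $m\ell_0=\ell$, such that
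\[
\Phi_*(w)=x^{-1}h_\Phi(\ell,mw,\ell)\,x=\Phi_*(u^{-1}(mw)u)
\]
for all closed walks $w$ at $s(\ell_0)$. Hence $m$ fixes the class $\psi\circ\Phi_*\in H^1(\cG,\RR)$. The stabilizer of this class is thus transitive on lines. By Lemma \ref{tree}, $\psi$ factors through $\pi$. Real characters separate the points of $\overline H_V$, so the claim follows.

The group $H/K_t$ is therefore the product of $n$ normal cyclic subgroups, with generators $z_i$ satisfying $\pi(z_i)=a_{V_i}$. Each of its elements has the form $z_1^{j_1}\cdots z_n^{j_n}$. Since the $a_{V_i}$ are independent, $\pi$ is injective on $H/K_t$. Thus $K=K_t$.
\end{proof}

We now return to the boundary. By (B1), Lemma \ref{h}(c), (\ref{translate}) and Proposition \ref{transport}, the group $H(f)$ depends only on $\w=\w_f$. Denote it by $H(\w)$. For $\w,\w'\in\Om^\eta$, choose flats $f,g$ which agree towards $-C_+$, with $f[-C_+]=\eta$, $\w_f=\w$ and $\w_g=\w'$. The pair is unique up to simultaneous translation, so we may define
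\[
h_\eta(\w',\w)=h(g,f).
\]

\begin{lemma}\label{eta}
Let $\w,\w',\w''\in\Om^\eta$ and $\g\in\G$.
\begin{itemize}
\item[(a)] $h_\eta(\w'',\w')h_\eta(\w',\w)=h_\eta(\w'',\w)$, and $h_\eta(\w',\w)=1$ for $\w'$ near $\w$.
\item[(b)] $h_{\g\eta}(\g\w',\g\w)=c(\g,\w')h_\eta(\w',\w)c(\g,\w)^{-1}$.
\item[(c)] The elements $h_\eta(\w',\w)$ and $c(\g,\w)$ conjugate $H(\w)$ onto $H(\w')$ and $H(\g\w)$ respectively.
\item[(d)] If $\w,\w'$ are adjacent, the coset $h_\eta(\w',\w)H(\w)$ does not depend on the common opposite $\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a), (b), (c) follow from (B2), Lemma \ref{h} and Proposition \ref{transport}, since the linear parts of the elements of $A$ permute the $V_i$.

For (d), let $f,g$ be as above, and let $f[Q]$ be the common panel of $\w$ and $\w'$, where $Q=C_+\cap V_i$. By the uniqueness in (B2), $g$ is obtained from $f$ by a move across $V_i$. So $f=\Phi\ell_0$ and $g=\Phi\ell_1$ for a $V_i$-chart $\Phi$, where $\ell_0,\ell_1$ agree on a half-line.

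Let $f',g'$ be the flats associated with another opposite $\eta'$, translated so that $f'$ agrees with $f$ towards $C_+$. By (B5) and (B4), both lie in a chart $\Psi$ asymptotic to $\Phi$ along $Q$. For every line $\ell$ we have $\w_{\Psi\ell}=\w_{\Phi\ell}$, and so $h(\Psi\ell,\Phi\ell)=1$. By (\ref{square}), $h(\Psi\ell_1,\Psi\ell_0)=h(g,f)$. For a suitable $a\in\ZZ a_{V_i}$, the sequence
\[
f',\quad \Psi\ell_0,\quad \Psi\ell_1,\quad (g')^a,\quad (f')^a
\]
is a $V_i$-path. Its first and third steps have trivial holonomy, by Lemma \ref{h}(c). Therefore $h_{\eta'}(\w',\w)^{-1}h_\eta(\w',\w)\in H(\w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $\w_0\in\Om$ and put $H=H(\w_0)$. Given $\w$, choose a gallery from $\w_0$ to $\w$ and, by (B3), a chamber $\eta$ opposite all its terms. Define
\[
B(\w)=h_\eta(\w,\w_0)H\in\La/H .
\]
For a fixed gallery this is independent of $\eta$, by Lemma \ref{eta}(a),(c),(d) and induction along the gallery. Any two galleries admit a common $\eta$, so $B$ is well defined. Every element of $B(\w)$ conjugates $H$ onto $H(\w)$. By Lemma \ref{eta}(d),
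\begin{equation}\label{parallel}
B(\w')=h_\eta(\w',\w)B(\w)
\end{equation}
for adjacent $\w,\w'\in\Om^\eta$, and hence whenever $\w,\w'$ are joined by a gallery in $\Om^\eta$.

The map $B$ is locally constant. To see this, take a flat $f$ with $\w_f=\w$, and a chamber $\eta$ opposite every $f[C]$. If $\w'$ is near $\w$, then (B2) gives a flat $g$, with $\w_g=\w'$ and $g[-C_+]=f[-C_+]$, which agrees with $f$ on a large ball. Since $\Om^\eta$ is open, it contains every $g[C]$. So it contains a gallery from $\w$ to $\w'$, passing through $f[-C_+]$. By (\ref{parallel}) and Lemma \ref{eta}(a), $B(\w')=B(\w)$ for $\w'$ near enough to $\w$.

Since $\pi(B(\w))=L$, there is a continuous choice of $b(\w)\in B(\w)\cap\ker\pi$. Put $c'(\g,\w)=b(\g\w)^{-1}c(\g,\w)b(\w)$. By Lemma \ref{eta}(c), this cocycle takes values in the normalizer of $H$. Let $\w,\w'$ be adjacent, with common opposite $\eta$. By (\ref{parallel}) and Lemma \ref{eta}(b),
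\begin{align*}
b(\w')&\in h_\eta(\w',\w)\,b(\w)H,\\
b(\g\w')&\in c(\g,\w')h_\eta(\w',\w)c(\g,\w)^{-1}\,b(\g\w)H .
\end{align*}
It follows that $c'(\g,\w')H=c'(\g,\w)H$. Any two chambers are joined by a gallery, so this coset depends only on $\g$, and it is multiplicative in $\g$.

Let $\widetilde\G$ be the union of these cosets. It is a group, and (\ref{goal}) holds. Since $\pi\circ c'=\beta$ and $\pi(H)=L$, the homomorphism $\pi$ maps $\widetilde\G$ onto $\G^\sharp$ with kernel $H\cap\ker\pi$. This kernel is finite by Proposition \ref{finite}.
\end{proof}

\begin{remark}
If the target group is torsion free, then $\rho$ factors through $\G^\sharp$. In particular $H^1(\G,C(\Om,\ZZ))$ is finitely generated. For a free uniform tree lattice, a cocycle may be prescribed arbitrarily on a set of free generators, and this cohomology group has infinite rank. The hypothesis $n\ge2$ is therefore necessary.
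\end{remark}

\section{The boundary algebra}\label{algebra}

We use two known facts. The action of $\G$ on $\Om$ is minimal, strongly proximal and topologically free \cite[Theorem 1.3 and Section 6]{CL}. It is also \emph{filling}: there is an integer $r$ such that any $r$ nonempty open sets have translates which together cover $\Om$. This follows from minimality and the existence of an element of $\G$ with an attracting fixed point; see \cite{JR} and \cite[Section 1.2]{CL}.

Note that, in a minimal strongly proximal action, a normal subgroup which preserves a probability measure acts trivially. Indeed, its invariant probability measures form a nonempty closed set, invariant under the whole group, which must contain every point mass.

\begin{proof}[Proof of Theorem \ref{main1}]
By \cite{Re} and \cite[Theorem 1.2]{Li}, condition (1) holds if and only if the transformation groupoids $\G\ltimes\Om$ and $\La\ltimes Y$ are isomorphic.

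Assume (1). An isomorphism of groupoids has the form $(\g,\w)\mapsto(c(\g,\w),\varphi(\w))$, where $\varphi$ is a homeomorphism and $c$ is a continuous cocycle. Apply Theorem \ref{main2}, and put
\[
c'=\rho\circ\widetilde\beta,\qquad \theta(\w)=b(\w)^{-1}\varphi(\w),\qquad \La_0=\rho(\widetilde\G).
\]
Let $F$ be the image under $\rho$ of the kernel of $\widetilde\G\to\G$. It is an amenable normal subgroup of $\La_0$, and there is a surjective homomorphism $\overline\rho:\G\to\La_0/F$ with $\overline\rho(\g)=c'(\g,\w)F$. The map $\theta$ is a local homeomorphism. For all $\w,\w'$, the map $\g\mapsto c'(\g,\w)$ is a bijection
\begin{equation}\label{faithful}
\{\g\in\G\ ;\ \g\w=\w'\}\longrightarrow\{\lambda\in\La\ ;\ \lambda\theta(\w)=\theta(\w')\}.
\end{equation}

The open set $Y_0=F\theta(\Om)$ is $\La_0$-invariant. Its translates $\lambda Y_0$, for $\lambda\in\La/\La_0$, cover $Y$, and they are disjoint by (\ref{faithful}). Hence $\La_0$ has finite index, $Y_0$ is compact, and $Y=\La\times_{\La_0}Y_0$.

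Choose an $F$-invariant probability measure on $Y_0$. It gives positive mass to $\theta(\Om)$, so its pullback under the local homeomorphism $\theta$ is a finite nonzero measure on $\Om$. If $\g\in\ker\overline\rho$, then $\theta\circ\g$ is locally the composite of $\theta$ with an element of $F$. So $\ker\overline\rho$ preserves this measure, and is therefore trivial. Thus $\overline\rho$ is an isomorphism.

If $x\theta(\w)=\theta(\w')$ with $x\in F$, then (\ref{faithful}) now gives $x=1$ and $\w=\w'$. So $(x,\w)\mapsto x\theta(\w)$ is a homeomorphism of $F\times\Om$ onto $Y_0$. Hence $F$ is finite and acts freely, and $\overline\rho,\theta$ conjugate the action of $\G$ on $\Om$ to that of $\La_0/F$ on $Y_0/F$.

Put $k=|F|\cdot[\La:\La_0]$. The space $Y$ is a disjoint union of $k$ translates of $\theta(\Om)$. It is also equidecomposable with $\theta(\Om)$, by the piecewise translation $\theta\circ\varphi^{-1}$. Therefore $k-1$ annihilates the class of $1$ in $C(Y,\ZZ)_\La$. The isomorphism of groupoids identifies this class with $[\id]$, and (2) follows.

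Assume (2). Since $\Om$ is a Cantor set, the finite covering $Y_0\to\Om$ has a continuous section. The space $Y$ is a disjoint union of $k$ translates of its image, and the restriction of $\La\ltimes Y$ to that image is $\G\ltimes\Om$. So $\La\ltimes Y$ is the product of $\G\ltimes\Om$ with the full equivalence relation on $k$ points. It suffices to show that $k$ copies of $\Om$ are equidecomposable with one copy, using clopen pieces.

This is a standard argument of Cuntz type. Consider the monoid of equidecomposability classes of compact open subsets of $\Om\times\mathbb N$, and let $u$ be the class of $\Om$. Its Grothendieck group is $C(\Om,\ZZ)_\G$, so $ku+z=u+z$ for some $z$. The filling property, applied to two collections of $r$ nonempty clopen sets, all disjoint, gives $u=2u+y$ for some $y$. Hence every class is a summand of $u$. In particular $z$ is, so $(k+1)u=2u$. Then
\[
ku=(k+1)u+y=2u+y=u ,
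\]
which proves (1).

Finally, suppose that (2) holds and that $Y$ is minimal and strongly proximal. Then its finite factor $\La/\La_0$ is a point. The finite normal subgroup $F$ acts both trivially and freely, so $k=1$.
\end{proof}

Corollary \ref{cor} follows, because topologically free minimal actions on the Cantor set have isomorphic groupoids if and only if they have isomorphic topological full groups \cite[Theorem 3.10]{Ma}.

\begin{example}
There are four nonisomorphic type preserving lattices which act regularly on the chambers of an $\widetilde A_2$ building of order $2$, and they have the same boundary algebra \cite{R3}. By Corollary \ref{cor}, no two of the resulting four Cartan subalgebras are related by an automorphism of that algebra. The four topological full groups are pairwise nonisomorphic.
\end{example}

\section{The class of the identity}\label{identity}

Assume the hypotheses of Theorem \ref{main3}. Each panel of $\D$ lies in $q+1$ chambers, the vertex types form the group $\ZZ/(n+1)\ZZ$, and $\G$ acts on types by translations. Put $[j]=(q^j-1)/(q-1)$. If $\G$ has $n_0$ orbits of vertices, then it has $n_0[1][2]\cdots[n+1]/(n+1)$ orbits of chambers, and a count of simplices gives \cite{Se}
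\begin{equation}\label{euler}
\chi(\G)=\frac{n_0}{n+1}\prod_{j=1}^n(1-q^j).
\end{equation}

Call a directed edge \emph{positive} if it raises the type by one. For each vertex $v$, the sector $[v,\w)$ contains exactly one positive edge with origin $v$. For a positive edge $e$ with origin $v$, let $\Om_e$ be the clopen set of those $\w$ for which this edge is $e$.

Let $\s$ be a chamber, let $v_j$ be its vertex of type $j$, and put $e_j=(v_j,v_{j+1})$. The positive edges at $v_0$ are the points of a projective space, in which $v_j$ is a subspace with $[j]$ points, for $1\le j\le n$. Interpret $v_0$ as the empty subspace and $v_{n+1}$ as the whole space. Then
\begin{equation}\label{partition}
\Om_{e_j}=\bigsqcup\{\Om_e\ ;\ e\in v_{j+1}-v_j\}\qquad(0\le j\le n).
\end{equation}
Indeed, any $\w$ lies with $\s$ in an apartment, whose vertex set may be identified with $\ZZ^{n+1}/\ZZ(1,\dots,1)$ so that $v_{j+1}-v_j$ is the $j$th basis vector. The positive edges of the sectors towards $\w$ all point along a single basis vector. Both sides of (\ref{partition}) contain $\w$ exactly when it is the $j$th one. In particular the sets $\Om_{e_j}$ partition $\Om$.

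A \emph{measure} will now mean a finitely additive $\QQ$-valued function on clopen sets. For measures $\mu_0,\dots,\mu_n$, define
\[
D_\s(\mu_0,\dots,\mu_n)=\det\big(\mu_i(\Om_{e_j})\big)_{0\le i,j\le n}.
\]
This is a version of the modular symbol of \cite{AR}. If $\s$ runs over the chambers containing a fixed panel, then
\begin{equation}\label{cycle}
\sum_\s D_\s(\mu_0,\dots,\mu_n)=0 .
\end{equation}
By cyclic symmetry we may assume that the panel omits $v_1$. By (\ref{partition}), the set $U=\Om_{e_0}\cup\Om_{e_1}$ is independent of $\s$, and the $q+1$ sets $\Om_{e_0}$ partition it. Add column $0$ to column $1$ and sum over $\s$. The result is a determinant with two columns equal to $(\mu_i(U))_i$, which proves (\ref{cycle}).

\begin{lemma}\label{sum}
Let $(\mu_v)$ be a $\G$-equivariant family of measures of total mass one, indexed by the vertices of $\D$. Then
\[
\sum_{\s\bmod\G}D_\s(\mu_{v_0},\dots,\mu_{v_n})=\chi(\G).
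\]
\end{lemma}

\begin{proof}
The summand is $\G$-invariant, since a rotation of types permutes rows and columns alike. Both sides are multiplied by the index on passing to a subgroup of finite index, so assume that $\G$ is type preserving.

We first show that the sum does not depend on the family. It is enough to alter the measures at the vertices of one type, say type $0$. So we must show that, for a fixed vertex $v_0$ and a measure $\nu$ of mass zero,
\[
\sum_{\s\ni v_0}D_\s(\nu,\mu_{v_1},\dots,\mu_{v_n})=0 .
\]
Let $\lambda$ be any measure of mass one. Then $D_\s(\nu,\mu_{v_1}-\lambda,\dots,\mu_{v_n}-\lambda)=0$, because all row sums vanish. Expanding, we find that $D_\s(\nu,\mu_{v_1},\dots,\mu_{v_n})$ is a sum of $n$ determinants, in the $i$th of which $\mu_{v_i}$ is replaced by $\lambda$. The $i$th determinant sums to zero as $v_i$ varies, by (\ref{cycle}).

Since $\G$ acts freely on vertices, we may now choose the family so that $\mu_v(\Om_e)=1/[n+1]$ for every positive edge $e$ with origin $v$. By (\ref{partition}), each matrix is then $1/[n+1]$ times the circulant with first row $(1,q,\dots,q^n)$. This circulant has determinant $(1-q^{n+1})^n$, so each summand is $(1-q)^n/[n+1]$. Multiplying by the number of orbits of chambers gives (\ref{euler}).
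\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $N$ be the order of $[\id]$, or any positive integer if that order is infinite. Since $\QQ/N\ZZ$ is divisible, there is a $\G$-invariant homomorphism $C(\Om,\ZZ)\to\QQ/N\ZZ$ sending $1$ to $1$. The group $C(\Om,\ZZ)$ is free abelian, with a basis containing $1$. So this homomorphism lifts to a measure $\mu$ of mass one, and $\g\mu-\mu$ takes values in $N\ZZ$ for every $\g\in\G$.

Put $\mu_{\g v}=\g\mu$, for $v$ in a set of representatives of the vertex orbits. In the matrix defining $D_\s(\mu_{v_0},\dots,\mu_{v_n})$, subtract row $0$ from the other rows, and then add all the other columns to column $0$. That column becomes $(1,0,\dots,0)$. What remains is an $n\times n$ determinant with entries in $N\ZZ$. By Lemma \ref{sum}, $N^n$ divides $\chi(\G)$. As $\chi(\G)\ne0$, the order of $[\id]$ is finite.
\end{proof}

\begin{remark}\label{RSconj}
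An $\widetilde A_2$ group is a type rotating group acting regularly on the vertices of an $\widetilde A_2$ building. Robertson and Steger showed that the order of the identity class in $K_0(\cA(\G))$ is then a multiple of $N_0=(q-1)/\gcd(3,q-1)$ and a divisor of $q^2-1$ \cite[Section 8]{RS}. They conjectured that it equals $N_0$, and this has been verified for particular families \cite{V,KR}.

If $\G$ is torsion free, then $\chi(\G)=(q-1)^2(q+1)/3$. By Theorem \ref{main3}, $(N/N_0)^2$ divides $3(q+1)$ if $q\equiv1\pmod3$, and divides $(q+1)/3$ otherwise. The conjecture therefore holds for every torsion free $\widetilde A_2$ group for which $q+1$ is square free. The general case is not settled here.
\end{remark}

\section{Appendix: Invariant classes on a tree}\label{appendix}

\noindent{\em Proof of {\rm Lemma \ref{tree}}.}
We use induction on $k\ge0$. Represent the class by a function $\phi$ on the segments of length $k+1$. For a function $u$ on the segments of length $k$, let $du$ be its value on the final subsegment minus its value on the initial one. The hypothesis is that $\phi\circ m-\phi$ has the form $du$ for each $m\in M$. We must show that $\phi$ differs from a constant by such a coboundary.

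If $k=0$, then $\phi(x,y)+\phi(y,x)$ is an $M$-invariant function on the geometric edges of $T$. It is therefore a constant $2\kappa$. The function $\phi-\kappa$ is antisymmetric, and is a coboundary because $T$ is a tree.

Let $k\ge1$. Fix a segment $s$ of length $k-1$, and write $xsy$ for its extensions by one vertex at each end. Since $M$ is transitive on lines, the stabilizer of $s$ acts transitively on this finite set. For $m$ in the stabilizer, $\phi\circ m-\phi$ is on this set the sum of a function of $x$ and a function of $y$. The average of $\phi\circ m$ over the induced finite permutation group is constant, so $\phi$ itself is such a sum. Letting $s$ vary, we obtain functions $\phi_1,\phi_2$ on the segments of length $k$ with
\[
\phi(xsy)=\phi_1(xs)+\phi_2(sy).
\]
After subtracting $d\phi_2$, we may assume that $\phi(xsy)=\phi'(xs)$, where $\phi'=\phi_1+\phi_2$. Thus $\phi$ is the pullback of $\phi'$ under the map $\cG_k\to\cG_{k-1}$ which deletes the last vertex of a segment.

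For $m\in M$ there is a function $u$ with
\[
(\phi'\circ m-\phi')(xs)=u(sy)-u(xs).
\]
Any two choices of $y$ are compatible with a common choice of $x$, since all vertices of $T$ have degree at least three. Hence $u(sy)=u'(s)$ for some function $u'$, and $\phi'\circ m-\phi'=du'$ on $\cG_{k-1}$. By induction $\phi'$ is cohomologous to a constant, and therefore so is $\phi$. \qed

\end{document}
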